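\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\form}{\mathcal{E}}
\newcommand{\den}{\mathcal{D}}
\newcommand{\good}{\mathcal{G}}
\newcommand{\e}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A single island for a perturbed lattice potential]
{Concentration on a single island for the parabolic Anderson problem with a perturbed lattice potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parabolic Anderson problem is studied for a nonnegative potential carried by a randomly perturbed lattice. With probability tending to one, almost all the mass of the solution at time $t$ is shown to lie in a single ball whose radius is a power of $\log t$. This holds in every dimension, for lattice valued and continuous displacements, and for short and long tailed single site potentials. The asymptotic laws of the position of the ball and of the total mass are determined. For continuous displacements and slowly decaying potentials they yield explicit scaling limits.
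\end{abstract}
\maketitle

\section{Introduction}
We ask where the mass is located in the solution $v_\xi(t,x;x_0)$ of
\begin{equation}\label{PAM}
\frac{\partial}{\partial t}v=\frac12\Delta v-V_\xi v\quad\text{on }(0,\infty)\times\R^d,\qquad v(0,\cdot)=\delta_{x_0},
\end{equation}
where
\[
V_\xi(x)=\sum_{q\in\Z^d}u(x-X_q),\qquad X_q=q+\xi_q,
\]
and the displacements $\xi_q$ are independent and identically distributed. The points $X_q$ are called traps. In terms of a Brownian motion $(B_s)$ with law $P_{x_0}$, the total mass is
\[
v_\xi(t;x_0)=E_{x_0}\Big[\exp\Big\{-\int_0^tV_\xi(B_s)\,ds\Big\}\Big].
\]
The normalized solution is the density of $B_t$ under the path measure
\[
dQ_t=\frac1{v_\xi(t;x_0)}\exp\Big\{-\int_0^tV_\xi(B_s)\,ds\Big\}\,dP_{x_0}.
\]

Fukushima and Ueki \cite{FU11} studied the moments of the total mass as evidence for the belief that the solution lives on a small part of space. Theorem~\ref{main} below proves this belief in a strong form: one small island carries the mass. Theorem~\ref{limit} gives scaling limits for long tailed potentials.

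\subsection{Basic assumptions}
Let $d\ge1$, $\theta>0$ and $\alpha>d$. We assume that
\begin{equation}\label{u}
0\le u(x)\le C(1+|x|)^{-\alpha},\qquad \int u(x)\,dx>0 .
\end{equation}
Under $\P_\theta$, each $\xi_q$ has a density proportional to $\exp(-|x|^\theta)$ with respect to either the counting measure on $\Z^d$ (the \emph{lattice case}, as in \cite{FU11}) or the Lebesgue measure (the \emph{continuous case}, as in \cite{Fuk09a,FU10}). Condition \eqref{u} covers all bounded nonnegative potentials of \cite{FU11}, as well as compactly supported ones. Unbounded and negative $u$ are not treated here.

\subsection{Motivation}
The papers \cite{Fuk09a,FU10,FU11} determine the order of $\log\E_\theta[v_\xi(t;x_0)]$ and describe its leading term, either explicitly or by a variational expression. The order of the almost sure decay is found in \cite{Fuk09b} for compactly supported $u$. These results do not locate the mass. As explained in \cite[Sections 1.2 and 3.2]{FU11}, moments give only indirect information on it, and to our knowledge no spatial concentration has been proved for this model.

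More is known for other potentials. For Poissonian obstacles, Sznitman \cite{Szn98} proved concentration on $t^{o(1)}$ islands of size $t^{o(1)}$. For unbounded independent potentials on $\Z^d$, concentration on few islands was proved in \cite{GKM07}, and on one island, with a scaling limit, in \cite{KLMS09,BKS18} among other works. The closest result to ours is the one-city theorem of Ding and Xu \cite{DX20} for a random walk among independent Bernoulli obstacles. It builds on \cite{DX19} and is refined in \cite{DFSX21}.

The perturbed lattice differs from these models in two respects. Its potential has correlations of infinite range, and a trap can be moved but never removed.

\subsection{Main result}
Write $\Lambda_R(y)=y+(-R/2,R/2)^d$ and $\Lambda_R=\Lambda_R(0)$. Let $\lambda_\xi(U)$ be the bottom of the Dirichlet spectrum of $-\Delta/2+V_\xi$ in an open set $U$. With $\tau(y)$ the hitting time of the closed unit ball centered at $y$, put
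\[
e_\xi(x,y)=E_x\Big[\exp\Big\{-\int_0^{\tau(y)}V_\xi(B_s)\,ds\Big\}:\tau(y)<\infty\Big].
\]
Lemma~\ref{shape} provides a deterministic function $\beta$, the Lyapunov exponent, such that $-\log e_\xi(x_0,y)\sim\beta(y)$ as $|y|\to\infty$. It is convex, positively homogeneous, and positive away from $0$. Let $\ball=\{\beta\le1\}$.

Put $L=\lceil t^{1/10}\rceil$, and let $z_t$ be the minimizer of
\[
t\lambda_\xi(\Lambda_L(z))+\beta(z),\qquad z\in L\Z^d .
\]
Ties are always broken lexicographically. Finally, define
\begin{align*}
m_t(s)&=|\ball|\,L^{-d}\,\E_\theta\big[(s-t\lambda_\xi(\Lambda_L))_+^d\big],\\
f_t(x)&=L^{-d}\,\E_\theta\big[\exp\{-m_t(t\lambda_\xi(\Lambda_L)+\beta(x))\}\big].
\end{align*}

\begin{thm}\label{main}
There are a constant $A=A(d,\theta,u)$ and points $Z_t\in\Lambda_L(z_t)$, depending only on $t$ and $\xi$, such that the following hold for every $x_0$ as $t\to\infty$.
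\begin{enumerate}
\item[(i)] For every $\e_0\in(0,1)$,
\[
Q_t\Big(\sup_{\e_0t\le s\le t}|B_s-Z_t|\le(\log t)^A\Big)\longrightarrow1
\]
in $\P_\theta$-probability. In particular,
\[
\frac1{v_\xi(t;x_0)}\int_{|x-Z_t|\le(\log t)^A}v_\xi(t,x;x_0)\,dx\longrightarrow1
\]
in $\P_\theta$-probability.
\item[(ii)] In $\P_\theta$-probability, $\log|Z_t|/\log t\to1$ and
\[
\log v_\xi(t;x_0)=-t\lambda_\xi(\Lambda_L(z_t))-\beta(z_t)+o(|Z_t|).
\]
\item[(iii)] The function $f_t$ is a probability density, and
\begin{gather*}
\sup_{s\in\R}\big|\P_\theta(-\log v_\xi(t;x_0)>s)-e^{-m_t(s)}\big|\longrightarrow0,\\
\sum_{z\in L\Z^d}\Big|\P_\theta(z_t=z)-\int_{\Lambda_L(z)}f_t(x)\,dx\Big|\longrightarrow0 .
\end{gather*}
\end{enumerate}
\end{thm}

The meaning is that a surviving path pays $\beta(z)$ to reach an island at $z$, and then pays the eigenvalue of the island per unit time. The candidates form approximately a Poisson cloud, in which $m_t(s)$ is the mean number with total cost below $s$. Since $f_t$ is a function of $\beta$, the direction $Z_t/|Z_t|$ converges in law to the direction of a uniform point of $\ball$.

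The laws in (iii) become explicit in the long tailed case. Let
\[
c_*=\int_{\R^d}\inf_{\zeta\in\R^d}\Big(\frac{C_0}{|q+\zeta|^\alpha}+|\zeta|^\theta\Big)dq,\qquad
R_t=t\Big(\frac{d(\alpha+\theta)\log t}{(\alpha-d)c_*}\Big)^{-\frac{\alpha+\theta}{d+\theta}} .
\]
Here $c_*$ is the constant $c(d,\alpha,\theta,C_0)$ of \cite{FU10,FU11}.

\begin{thm}\label{limit}
Consider the continuous case with $d<\alpha<d+2$. Suppose that $u$ is positive and $C^1$, and that with $u_0(x)=C_0|x|^{-\alpha}$, $C_0>0$,
\[
u(x)=u_0(x)(1+o(1)),\qquad \nabla u(x)=\nabla u_0(x)+o(|x|^{-\alpha-1})
\]
as $|x|\to\infty$. Then $Z_t/R_t$ converges in law to the density $e^{-\beta(x)}/(d!\,|\ball|)$. Moreover, there are deterministic $a_t$ such that
\[
\P_\theta\Big(\frac{\log v_\xi(t;x_0)+ta_t}{R_t}\le y\Big)\longrightarrow\exp\{-d!\,|\ball|\,e^{-y}\},\qquad y\in\R .
\]
\end{thm}

We do not prove such scaling limits in the lattice case or for $\alpha\ge d+2$, and we do not optimize $A$.

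That the random positions of the islands can break ties between them is an idea of \cite{DX20}, where it is combined with a convergence rate for the cost of travel. We need only the first order of this cost, and no description of the optimal clearings. The main steps are Lemma~\ref{visit}, which shows that resting in clearings does not make travel cheaper, and Lemma~\ref{move}, which lowers an eigenvalue by moving one trap. The proof of Theorem~\ref{limit} stretches the configuration slightly, in the spirit of Sznitman's expansion of a Poisson cloud \cite{Szn23}.

\section{Proof of Theorem \ref{main}}

\subsection{Preliminary estimates}
From now on we drop the subscripts $\xi$ and $\theta$. We take $t$ large and put $\ell=\log t$ and $\sigma=\min\{1,\alpha-d\}$. The constants $c,C>0$, including those in exponents, depend only on $d,\theta,u$ and may change from line to line.

Let $\form(f)=\int(|\nabla f|^2/2+Vf^2)$, let $H_U$ be the Dirichlet operator in $U$, and let $p_s(x,y)$ be the kernel of $\exp\{-s(-\Delta/2+V)\}$. The \emph{weight} of a set $\Gamma$ of paths of duration $s$ started at $x$ is $E_x[\exp\{-\int_0^sV(B_{s'})ds'\}:\Gamma]$.

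The IMS localization formula \cite[Theorem 3.2]{CFKS} gives, for $R\ge2$ and with $\lambda(\emptyset)=\infty$,
\begin{equation}\label{IMS}
\lambda(U)\ge\inf_{y\in\Z^d}\lambda(U\cap\Lambda_R(y))-CR^{-2}.
\end{equation}
Next, let $U\subset\Lambda_{4t}$ be open, and suppose that $\|1_Ge^{-H_U}1_G\|\le e^{-\mu}$ on $L^2(U)$ for a Borel set $G$ and some $\mu\le1$. Then, for any starting point,
\begin{equation}\label{semi}
\begin{gathered}
\text{the paths of duration $s$ that stay in $U$ and lie in $G$}\\
\text{at the integer times in $(0,s)$ have weight at most } t^Ce^{-\mu s}.
\end{gathered}
\end{equation}
For integer $s\ge1$ the same bound holds for the density of the endpoint. Indeed, the first and last unit steps are handled by $\sup_x\|p_1(x,\cdot)\|_2\le C$. The choice $G=\R^d$ is allowed when $\mu\le\lambda(U)$.

Tile $\R^d$ by the cubes $n(k+[0,1)^d)$, $k\in\Z^d$, with $n$ a large integer. Call a tile \emph{vacant} if it contains $X_q$ for none of its own lattice points $q$. Different tiles are vacant independently. The lattice points in the middle of a vacant tile have $|\xi_q|\ge n/4$, so each tile is vacant with probability at most $\exp(-cn^{d+\theta})$.

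If a cube $Q$ of side $n$ contains a trap, then $V\ge c$ on a set of measure at least $c$ in the concentric cube $Q'$ of side $n+C$. The Poincar\'e inequality on $Q'$ then gives
\begin{equation}\label{poincare}
\int_Qf^2\le Cn^{d+2}\int_{Q'}\Big(\frac12|\nabla f|^2+Vf^2\Big).
\end{equation}
Put $c_0=\sigma/(3(d+\theta))$ and $\gamma=\ell^{-c_0/2}$. The vacant tiles of side $\lfloor\ell^{c_0/(2d+5)}\rfloor$ are called \emph{holes}, and $\den$ is their union. Summing \eqref{poincare} over the other tiles, we get
\begin{equation}\label{form}
\form(f)\ge\gamma\int_{\den^c}f^2 .
\end{equation}

Define $b$ and $h$ by $b^\theta=h^{d+\theta}=\ell^{1+\kappa}$, where $\kappa>0$ is so small that
\begin{equation}\label{cheap}
h^\theta+hb^{\theta-1}=o(\ell).
\end{equation}
Let $\good$ be the event that the following hold.
\begin{enumerate}
\item[(G1)] $|\xi_q|\le b$ for $|q|\le t^3$, and $|\xi_q|\le|q|/2$ for $|q|>t^3$.
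\item[(G2)] Every cube of side $h$ in $\Lambda_{t^2}$ contains a trap.
\item[(G3)] Every ball of radius $\ell^{A_3}$ centered in $\Lambda_{t^2}$ meets at most $\ell^2$ holes.
\end{enumerate}
The constant $A_3$ is taken large in Lemmas~\ref{visit} and~\ref{move}, and no other exponent depends on it. By union bounds and the independence of the tiles, $\P(\good^c)$ decays faster than any power of $t$.

\begin{lem}\label{basic}
Assume {\upshape(G1)}.
\begin{enumerate}
\item[(a)] For $x\in\Lambda_{t^2}$ and $2b\le R\le t$, we have $V(x)\le Cb^d$ and
\[
\sum_{q:|q-x|\ge R}(1+|x-X_q|)^{-\alpha}\le CR^{-\sigma}.
\]
\item[(b)] If $Q\subset\Lambda_{4t}$ is a cube of side $R\ge b^d$ and $\lambda(Q)\le1$, then
\[
p_s(x,y)\ge\exp\{-s\lambda(Q)-CR^2\}\qquad(x,y\in Q,\ s\ge1).
\]
\item[(c)] For $x,x'\in\Lambda_{5t}$ and any $z$,
\[
e(x,z)\ge\exp\{-Cb^d(1+|x-x'|)\}\,e(x',z).
\]
\end{enumerate}
\end{lem}

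\begin{proof}
In the sum in (a) we have $|x-X_q|\ge|x-q|/4$. This proves (a), since $u$ is bounded.

Keeping a Brownian bridge within distance one of a segment, we get
\begin{equation}\label{bridge}
p_s(x,y)\ge\exp\{-C(|x-y|^2+b^d)\}\qquad(1\le s\le2,\ x,y\in\Lambda_{6t}).
\end{equation}
The normalized ground state $\phi\ge0$ in $Q$ satisfies $\phi=e^{\lambda(Q)}e^{-H_Q}\phi\le C$, so $\int\phi\ge c$. Hence $\langle1,e^{-sH_Q}1\rangle\ge ce^{-s\lambda(Q)}$. Using \eqref{bridge} for the first and last unit steps gives (b).

Since $V\ge0$, the Markov property gives
\begin{equation}\label{super}
\int p_s(x,y)e(y,z)\,dy\le e(x,z).
\end{equation}
The function $e(\cdot,z)\le1$ equals one on the unit ball around $z$ and is subharmonic outside it. Thus $e(x',z)\le C\int_{|y-x'|\le3}e(y,z)\,dy$. With \eqref{bridge} and \eqref{super}, this proves (c) for $|x-x'|\le1$. The general case follows by iteration.
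\end{proof}

\subsection{The cost of travel}
The next lemma is a version of Sznitman's shape theorem \cite[Theorem 5.2.5]{Szn98}; see \cite{BL19} for general stationary potentials. We include the proof, which follows the usual lines.

\begin{lem}\label{shape}
There is a deterministic, convex, positively homogeneous function $\beta$ with $c|y|\le\beta(y)\le C|y|$ such that, almost surely and for every $x_0$, $-\log e(x_0,y)/\beta(y)\to1$ as $|y|\to\infty$ in $\Z^d$.
\end{lem}

\begin{proof}
For $x,y\in\Z^d$, let $D(x,y)=-\log\inf_{|x'-x|\le1}e(x',y)$. This is nonnegative and stationary, and it obeys the triangle inequality by the strong Markov property. For neighbors $x,y$ we have $D(x,y)\le C(1+V^*(x))$, where $V^*(x)=\sum_q(1+|x-X_q|)^{-\alpha}$ has finite mean. By Kingman's theorem, $D(0,nx)/n$ converges almost surely to a constant $\beta(x)\le C|x|$. This limit is subadditive and positively homogeneous, and so extends to $\R^d$.

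Almost surely, (G1) holds for all large integers $t$. The average of $V^*$ over the lattice points of a cube of side $b$ in $\Lambda_{2t}$ is then bounded by a constant. Take a shortest lattice path from $x$ to $y$, where $x,y\in\Lambda_t$. Among its translates by $k\in\Lambda_b\cap\Z^d$, there is one along which the sum of $V^*$ is at most $C(|x-y|+1)$. Joining its ends to $x$ and $y$, we obtain
\[
D(x,y)\le C|x-y|+\ell^C .
\]
Approximating all directions by finitely many rational ones, we conclude that $D(0,y)=\beta(y)+o(|y|)$. By Lemma~\ref{basic}(c), the same holds for $-\log e(x_0,y)$.

For the lower bound on $\beta$, use tiles of a large fixed side $n$. By a Peierls argument, almost surely every path from $0$ to a distant point $y$ meets at least $c|y|$ tiles which are not vacant. From any point of such a tile, the weight of the paths stopped on leaving the concentric cube of side $5n$ is at most $1-c$. Each such piece of path meets boundedly many tiles. The strong Markov property gives $e(0,y)\le e^{-c|y|}$.
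\end{proof}

The cubes $C_z=\Lambda_L(z)$, $z\in L\Z^d$, are called \emph{blocks}. A path \emph{visits} a block if it meets its closure. The following bound charges the full decay rate in time and almost the full cost of travel.

\begin{lem}\label{visit}
Assume $\good$. Let $U\subset\Lambda_{3t}$ be open, $\mu\le\min\{\lambda(U),\gamma^2\}$, $z\in L\Z^d\cap\Lambda_{4t}$, and let $j\in[0,t]$ be an integer. Then
\begin{multline*}
E_{x_0}\Big[e^{-\int_0^jV(B_s)ds}:B[0,j]\subset U,\ B\text{ visits }C_z\text{ during }[j,j+1]\Big]\\
\le e(x_0,z)^{1-8\gamma}\exp\{-\mu j+\ell^CL\}.
\end{multline*}
\end{lem}

\begin{proof}
Put $F=e(\cdot,z)^{1-8\gamma}$. By Lemma~\ref{basic}(c), the probability of visiting $C_z$ from $x\in U$ within unit time is at most
\[
C\exp\{-c(|x-z|-CL)_+^2\}\le e^{\ell^CL}F(x).
\]
It is therefore enough to prove that
\begin{equation}\label{goal}
E_{x_0}\Big[e^{-\int_0^jV(B_s)ds}F(B_j):B[0,j]\subset U\Big]\le F(x_0)\exp\{-\mu j+\ell^C\}.
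\end{equation}

We erase loops from $(B_0,B_1,\dots,B_j)$. Let $Q_1$ be the first hole entered by this sequence, and call the time interval from its first to its last visit to $Q_1$ a \emph{loop}. Let $Q_2$ be the first hole entered afterwards, and so on. This produces distinct holes $Q_1,\dots,Q_k$, with $k$ loops and $k+1$ complementary intervals, called \emph{crossings}. The path is outside $\den$ at the integer times interior to a crossing. For a given $k$, there are at most $t^{Ck}$ choices of the holes and the intervals. We fix one choice and estimate each piece.

For a loop of duration $s$ starting at $x\in Q_i$, \eqref{semi} and Lemma~\ref{basic}(c) give
\begin{equation}\label{loop}
E_x\Big[e^{-\int_0^sV}F(B_s):B[0,s]\subset U,\ B_s\in Q_i\Big]\le e^{\ell^C-\mu s}F(x).
\end{equation}

For a crossing, \eqref{form} and the operator monotonicity of the inverse give
\[
e^{-H_U}\le(1+H_U)^{-1}\le(1+\gamma1_{\den^c})^{-1}.
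\]
Hence $\|1_{\den^c}e^{-H_U}1_{\den^c}\|\le e^{-\gamma/2}$. Let $\Gamma$ be the set of paths of duration $s\ge1$ that stay in $U$ and avoid $\den$ at the integer times in $(0,s)$. We apply H\"older's inequality with the powers $1-8\gamma$, $4\gamma$, $4\gamma$, and then use \eqref{super}, \eqref{semi} and the Gaussian tail. For $R\ge0$, this gives
\begin{equation}\label{cross}
\begin{split}
E_x\Big[e^{-\int_0^sV}F(B_s):\Gamma,\ |B_s-x|\ge R\Big]
&\le F(x)\big(t^Ce^{-\gamma s/2}\big)^{4\gamma}\big(Ce^{-R^2/(4s)}\big)^{4\gamma}\\
&\le t^Ce^{-\mu s-R/\ell}F(x).
\end{split}
\end{equation}
The last step uses $\mu\le\gamma^2$ and $\gamma^2s+\gamma R^2/s\ge2\gamma^{3/2}R\ge R/\ell$.

By the Markov property, \eqref{loop} and \eqref{cross}, the paths with $k$ loops contribute at most
\[
F(x_0)e^{-\mu j}\max_{Q_1,\dots,Q_k}\exp\Big\{(k+1)\ell^{C_1}-\frac1\ell\sum_{i<k}\operatorname{dist}(Q_i,Q_{i+1})\Big\}
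\]
to \eqref{goal}, where $C_1$ does not depend on $A_3$. We require $A_3\ge C_1+4$. By (G3), any $\lceil\ell^2\rceil$ consecutive distances in the sum add up to at least $\ell^{A_3}/2$. So the bounds decay geometrically for $k>2\lceil\ell^2\rceil$, and summing over $k$ gives \eqref{goal}.
\end{proof}

\subsection{Lowering an eigenvalue}
We first note a crude bound. Let $n=\ell^{1/(2(d+\theta))}$. Move all traps with $|q|\le4\sqrt d\,n$ to within distance one of a fixed lattice point of norm about $4\sqrt d\,n$, and require $|\xi_q|\le|q|/2$ for the others. This has probability at least $\exp(-Cn^{d+\theta})$, and it forces $V\le Cn^{-\sigma}$ on $\Lambda_n$. Thus
\begin{equation}\label{crude}
\P(\lambda(\Lambda_n)\le\gamma^2)\ge\exp(-C\sqrt\ell\,).
\end{equation}
The next lemma says that the lower tail of a local eigenvalue has no jumps of polynomial size.

\begin{lem}\label{move}
There is $A_1$ with the following property. Let $g=\ell^{-A_1}$ and $r=\ell^{A_2}$, where $A_2$ is any sufficiently large constant. Then, uniformly in $E\le\gamma^2$,
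\[
\P(\lambda(\Lambda_r)\le E)\le t^{o(1)}\,\P(\lambda(\Lambda_{2r})\le E-10g)+\P(\good^c).
\]
\end{lem}

\begin{proof}
We require $A_3>A_2$. None of the exponents $C$ below depends on $A_2$. Assume $\good$ and $\lambda:=\lambda(\Lambda_r)\le E$. Let $\phi\ge0$ be the normalized ground state, extended by zero.

By \eqref{form}, $\int_\den\phi^2\ge1/2$. By (G3), some hole $Q$ has $\int_Q\phi^2\ge1/(2\ell^2)$. Since $\phi\le C$, it follows that $\int_Q\phi\ge c\ell^{-2}$. Also $\lambda\ge\ell^{-C}$, by (G2) and \eqref{poincare}.

Take a cube $Q'$ of side $\ell^C$, concentric with $Q$. Let $\chi$ be the Dirichlet ground state of $-\Delta/2$ in $Q'$, with maximum one, extended by zero. We choose the side so large that its eigenvalue is at most $\lambda/2$ and $\chi\ge1/2$ on $Q$. Then
\[
I:=\lambda\int\chi\phi\ge\ell^{-C},\qquad \frac12\int\nabla\chi\cdot\nabla\phi\le\frac I2,\qquad \form(\chi)\le\ell^C .
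\]
The middle inequality holds because $-\Delta\chi\le\lambda\chi$ in the sense of distributions on $\R^d$.

\emph{Case 1: $\int V\chi\phi\le I/4$.} For $s>0$, we have
\[
\form(\phi+s\chi)-\lambda\|\phi+s\chi\|_2^2\le-sI/2+s^2\form(\chi).
\]
Choosing $s=\ell^{-C}$ small, we get $\lambda(\Lambda_{2r})\le\lambda-\ell^{-C}$ without changing the configuration.

\emph{Case 2: $\int V\chi\phi>I/4$.} The Cauchy--Schwarz inequality gives $\int_{Q'}V\phi^2\ge\ell^{-C}$. By Lemma~\ref{basic}(a), at least half of this integral comes from the traps within distance $\ell^C$ of $Q'$, of which there are at most $\ell^C$. Put
\[
u_\phi(y)=\int u(x-y)\phi(x)^2dx .
\]
Then one of these traps has $u_\phi(X_{q_0})\ge w_0:=\ell^{-C}$.

For $1\le i\le2/w_0+1$, use (G2) to choose a trap $X_{q_i}\in\Lambda_h(X_{q_0}+ihe_1)$, where $e_1$ is the first coordinate vector. These traps are distinct, so $\sum_iu_\phi(X_{q_i})\le\int V\phi^2\le1$. One of the terms is therefore at most $w_0/2$. Hence, for some $i$,
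\[
u_\phi(X_{q_i})-u_\phi(X_{q_{i+1}})\ge w_0^2/6,\qquad |X_{q_i}-X_{q_{i+1}}|\le Ch .
\]
The function $u_\phi$ has Lipschitz constant at most $2\|u\|_\infty\|\nabla\phi\|_2\le C$. So moving the trap $q_i$ to any point within distance $cw_0^2$ of $X_{q_{i+1}}$ lowers $\form(\phi)$ by at least $w_0^2/12$. Note that $q_i\in\Lambda_{2r}$ if $A_2$ is large.

Choose $A_1$ so that the gain is at least $10g$ in both cases. It remains to bound the probability of Case 2 with a given $q_i=q$. Condition on all displacements other than $\xi_q$. Let $S$ be the set of values of $\xi_q$ for which $\lambda(\Lambda_{2r})\le E-10g$. Let $n$ be the infimum of $|\xi_q|$ over the values for which Case 2 occurs with $q_i=q$.

If there are such values, then $n\le b$, and their probability is at most $Cb^de^{-n^\theta}$. On the other hand, $S$ contains a ball of radius $cw_0^2$ whose center has norm at most $n+Ch$. In the lattice case this center is a lattice point. By \eqref{cheap},
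\[
\P(\xi_q\in S)\ge\ell^{-C}e^{-(n+Ch)^\theta}\ge t^{-o(1)}e^{-n^\theta}.
\]
Integrating over the other displacements and summing over $q\in\Lambda_{2r}$ completes the proof.
\end{proof}

We now fix $A_2$, large enough that also $r\ge2b+b^d+\ell$ and $r^{-\sigma}=o(g)$. We define $Z_t$ as the minimizer of $\lambda(\Lambda_r(y))$ over $y\in C_{z_t}\cap\Z^d$.

\subsection{Selection of the island}
Put $M=\sqrt L$ and fix $\e\in(0,\sigma/100)$. Then
\begin{equation}\label{errors}
tM^{-\sigma}+L^2+\ell^CL=o(t^{1-2\e}).
\end{equation}
Let
\[
a=\inf\{E:\P(\lambda(\Lambda_r)\le E)\ge t^{-d+\e}\},\qquad s^*=t(a-4g).
\]
By \eqref{crude}, $a\le\gamma^2$. A site $y\in\Z^d$ is called \emph{low} if $\lambda(\Lambda_r(y))\le a-g$. A given site is low with probability at most $t^{-d+\e}$.

\begin{lem}\label{low}
With probability tending to one, $\good$ and the following hold.
\begin{enumerate}
\item[(a)] No low site in $\Lambda_{4t}$ lies within sup-distance $3M$ of the boundary of a block, or within distance $t^{1-2\e}$ of the origin.
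\item[(b)] Any two low sites in $\Lambda_{4t}$ at distance at most $L^4$ are at sup-distance less than $3r$.
\item[(c)] $\lambda(\Lambda_{2r}(y))\le a-9g$ for some $y$ with $|y|\le t^{1-\e/(4d)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The expected number of sites violating (a) is $O(t^\e M/L+t^{\e-2d\e})$.

In the potential on a cube $\Lambda_R(y)$, keep only the traps with $q\in\Lambda_{R+2r}(y)$. This can only lower the eigenvalue, and on $\good$ it does so by at most $Cr^{-\sigma}=o(g)$. The truncated eigenvalues are independent when the enlarged cubes are disjoint.

Consequently, two sites at sup-distance at least $3r$ are both low with probability at most
\[
\big(\P(\lambda(\Lambda_r)<a)+\P(\good^c)\big)^2\le4t^{-2d+2\e}.
\]
Summing over $O(t^dL^{4d})$ pairs proves (b).

Lemma~\ref{move} with $E=a$ gives $\P(\lambda(\Lambda_{2r})\le a-10g)\ge t^{-d+\e/2}$. There are at least $t^{d-\e/4}\ell^{-C}$ independent trials within distance $t^{1-\e/(4d)}$ of the origin. This proves (c).
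\end{proof}

Let $C_z^-=\Lambda_{L-2M}(z)$. Let $\tilde\lambda_z$ be the principal eigenvalue in $C_z^-$ when only the traps with $q\in C_z$ are kept. These variables are independent and identically distributed. Put $\mu_z=\min\{\tilde\lambda_z,a-3g\}$. On the event of Lemma~\ref{low}, for blocks and open sets $U$ in $\Lambda_{3t}$,
\begin{gather}
\lambda(C_z)\le\lambda(C_z^-)\le\tilde\lambda_z+CM^{-\sigma},\label{upper}\\
\lambda(U)\ge\min\{\mu_z:C_z\cap U\ne\emptyset\}-CM^{-2}.\label{lower}
\end{gather}
The first bound follows from Lemma~\ref{basic}(a). For the second, \eqref{IMS} gives a cube $\Lambda_M(y)$ that meets $U$ and has eigenvalue at most $\lambda(U)+CM^{-2}$. If this eigenvalue exceeds $a-3g$, we are done. Otherwise \eqref{IMS} gives a low site within sup-distance $M$ of $y$. By Lemma~\ref{low}(a), $\Lambda_M(y)$ then lies in some $C_z^-$, and $\tilde\lambda_z\le\lambda(\Lambda_M(y))$.

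For $U=C_z$, this argument uses only $\good$ and the absence of low sites near $\partial C_z$. Therefore, for each $|z|\le t$,
\begin{equation}\label{couple}
\big|\min\{\lambda(C_z),a-3g\}-\mu_z\big|\le CM^{-\sigma}
\end{equation}
outside an event of probability $O(L^{d-1}Mt^{-d+\e})=o((L/t)^d)$.

By \eqref{IMS}, both $\P(\lambda(C_0)\le a-2g)$ and $\P(\tilde\lambda_0\le a-3g)$ are $O(L^dt^{-d+\e})$. In particular,
\begin{equation}\label{lip}
|m_t(s)-m_t(s')|\le Ct^{\e-1}|s-s'|\qquad(s,s'\le t(a-3g)).
\end{equation}

For $\nu\in[1/2,3/2]$, define
\[
\Psi_\nu(z)=t\tilde\lambda_z+\nu\beta(z).
\]
For $0\le s\le t$, the number of $z\in L\Z^d$ with $\nu\beta(z)\le s$ is $|\ball|(s/\nu L)^d+O((t/L)^{d-1})$, because $\ball$ is convex. Together with \eqref{couple}, this gives
\begin{equation}\label{count}
\sum_z\P(\Psi_\nu(z)\le s)=\nu^{-d}m_t(s)+o(1)
\end{equation}
uniformly in $s\le s^*$. The error is $O(Lt^{\e-1}+t^\e M^{-\sigma})+o(1)$. The events in the sum are independent and have uniformly small probabilities.

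Lemma~\ref{low}(c) and \eqref{lower} show that $\P(\min\Psi_1\le s^*)\to1$. Hence $m_t(s^*)\to\infty$. For fixed $k>0$, the solution $s(k)$ of $m_t(s)=k$ is thus below $s^*$ for large $t$, and
\begin{equation}\label{void}
\P(\min\Psi_\nu>s(k))\longrightarrow\exp(-\nu^{-d}k).
\end{equation}

\begin{lem}\label{gap}
For $\delta\in(0,1/2)$, let $\mathcal S_\delta$ be the event that some $z^*$ satisfies
\[
\Psi_{1+\delta}(z^*)\le s^*\quad\text{and}\quad\Psi_{1-\delta}(z)\ge\Psi_{1+\delta}(z^*)\ \text{ for all }z\ne z^*.
\]
Then $\lim_{\delta\downarrow0}\liminf_{t\to\infty}\P(\mathcal S_\delta)=1$.
\end{lem}

\begin{proof}
Let $s_0=-\infty$ and $s_j=s(j\delta^{3/4})$ for $1\le j\le J=\lceil1/\delta\rceil$. Let $z^*$ minimize $\Psi_{1+\delta}$. By \eqref{void}, the minimum exceeds $s_J$ with probability at most $\exp(-c\delta^{-1/4})+o(1)$.

Suppose that the minimum lies in $(s_j,s_{j+1}]$ with $j<J$, and that $\mathcal S_\delta$ fails. Then two different blocks satisfy both $\Psi_{1+\delta}>s_j$ and $\Psi_{1-\delta}\le s_{j+1}$. By \eqref{count}, the mean number of such blocks is
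\[
(1-\delta)^{-d}(j+1)\delta^{3/4}-(1+\delta)^{-d}j\delta^{3/4}+o(1)\le C\delta^{3/4}.
\]
By independence, there are two of them with probability at most $C\delta^{3/2}$. The sum over $j$ is $O(\delta^{1/2})$.
\end{proof}

\subsection{Completion of the proof}
Fix $\delta$. In Steps 1--4 we work on the intersection of $\mathcal S_\delta$ with the events of Lemmas~\ref{shape} and~\ref{low}. By Lemma~\ref{gap}, this suffices for convergence in probability. Write
\[
\mu^*=\tilde\lambda_{z^*}\le a-4g,\qquad w=\beta(z^*),\qquad \Psi^*=t\mu^*+w=o(t).
\]
Since $t(a-3g)\ge s^*$, the definition of $\mathcal S_\delta$ gives
\begin{equation}\label{margin}
t\mu_z+(1-\delta)\beta(z)\ge\Psi^*+\delta w\qquad(z\ne z^*).
\end{equation}

\emph{Step 1: the island and the lower bound.} Let $Z$ minimize $\lambda(\Lambda_r(y))$ over $y\in C_{z^*}\cap\Z^d$. By \eqref{upper} and \eqref{IMS},
\begin{equation}\label{core}
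\lambda(\Lambda_r(Z))\le\mu^*+g\le a-3g .
\end{equation}
So $Z$ is low, and $w\ge ct^{1-2\e}$ by Lemma~\ref{low}(a). All the errors in \eqref{errors} are therefore $o(w)$.

Blocks with $|z|>t$ have $\beta(z)\ge ct$. For the other blocks we compare $\lambda(C_z)$ with $\mu_z$ by \eqref{upper} and \eqref{lower}. Then \eqref{margin} shows that $z_t=z^*$ and $Z_t=Z$, and that
\[
t\lambda(C_{z_t})+\beta(z_t)=\Psi^*+o(w).
\]

Since $V\ge0$, extending the time horizon from $t$ to $\tau(z^*)+t$ only lowers the weight. Lemmas~\ref{basic}(b) and~\ref{shape} give
\begin{equation}\label{mass}
v(t;x_0)\ge e(x_0,z^*)\inf_{|x-z^*|\le1}v(t;x)\ge\exp\{-\Psi^*-o(w)\}.
\end{equation}

\emph{Step 2: the other blocks.} The paths that leave $\Lambda_{3t}$ have weight at most $e^{-ct}$, which is negligible by \eqref{mass}. For any other path, let $C_z$ be a visited block other than $C_{z^*}$ with the smallest $\mu_z$.

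Suppose that the path does not visit $C_{z^*}$, or that $\mu_z\le\mu^*+\delta w/(2t)$. Remove from $\Lambda_{3t}$ the closed blocks with a smaller value than $\mu_z$, except that in the second case $C_{z^*}$ is kept. The path stays in the remaining open set $U$, and \eqref{lower} gives
\[
\lambda(U)\ge\mu_z-\delta w/(2t)-CM^{-2}.
\]
Apply Lemma~\ref{visit} up to the unit interval in which $C_z$ is first visited, and \eqref{semi} afterwards. Lemma~\ref{shape} gives $-(1-8\gamma)\log e(x_0,z)\ge(1-\delta)\beta(z)-O(1)$. So the weight of these paths is at most
\[
\exp\{-t\mu_z-(1-\delta)\beta(z)+\delta w/2+o(w)\}\le\exp\{-\Psi^*-\delta w/2+o(w)\},
\]
by \eqref{margin}. This remains negligible after summing over $z$.

We may thus keep only the paths that visit $C_{z^*}$ and stay in
\[
\Omega=\Lambda_{3t}\setminus\bigcup\big\{\overline{C_z}:z\ne z^*,\ \mu_z\le\mu^*+\delta w/(2t)\big\}.
\]
Since $\lambda(\Omega)\ge\mu^*-CM^{-2}$, the same argument bounds their weight by $\exp\{-\Psi^*+o(w)\}$. Hence
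\begin{equation}\label{logv}
-\log v(t;x_0)=\Psi^*+o(w).
\end{equation}
Also $t^{1-2\e}\le|Z_t|\le t$, and $Z_t$ does not depend on $\e$. This proves (ii).

\emph{Step 3: the arrival time.} Let $K$ be the closure of $\Lambda_{7r}(Z)$. Let $K^+=\Lambda_{9r}(Z)\subset C_{z^*}$, and let $\Omega'$ be the open ball of radius $L^4/2$ around $Z$. By Lemma~\ref{low}(b) and \eqref{IMS},
\[
\lambda(\Omega'\setminus K)\ge a-g-Cr^{-2}.
\]
Now apply \eqref{IMS} to $\Omega\setminus K$ at scale $M$. Use the last bound for the pieces that meet $C_{z^*}$, and \eqref{lower} for the others. As $a-4g\ge\mu^*+\delta w/t$, we get
\[
\lambda(\Omega\setminus K)\ge\mu^*+\delta w/(3t).
\]

A path started outside $K^+$ meets $K$ within unit time with probability at most $Ce^{-cr^2}\le t^{-2}$. With $G=\R^d\setminus K^+$ and $g'=\delta w/(4t)$, the Schur test therefore gives
\begin{equation}\label{norms}
\|1_Ge^{-H_\Omega}1_G\|\le e^{-(\mu^*+g')},\qquad\|1_Ge^{-H_{\Omega'}}1_G\|\le e^{-(a-2g)}.
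\end{equation}

Let $n=\lfloor\e_0t\rfloor$. Consider the remaining paths that avoid $K^+$ at all integer times up to $n$, and that first visit $C_{z^*}$ during $(j,j+1]$. On $[0,j]$, apply Lemma~\ref{visit} with $U=\Omega\setminus K$ and $\mu=\mu^*+g'$. On $[j+1,n]$, if it is nonempty, apply \eqref{semi} and \eqref{norms}. For the rest of the time use the bound on $\lambda(\Omega)$. The weight is at most
\[
\exp\{-\Psi^*-g'(n-1)+o(w)\}.
\]
Since $g'n\sim\e_0\delta w/4$, these paths are negligible, even after summing over $j$.

\emph{Step 4: the excursions.} The paths still to be discarded stay in $\Omega$, and reach distance $\ell^A$ from $Z$ after being in $K^+$ at an integer time. Each of them makes a \emph{long excursion}. This is a piece of path in $\Omega$ which starts in $K^+$ at an integer time, reaches distance $\ell^A$ from $Z$, avoids $K^+$ at the intermediate integer times, and ends either in $K^+$ at an integer time or at time $t$.

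Let $q_s(x,y)$, $x,y\in K^+$, be the weighted density of the long excursions of integer duration $s$. Choose $A$ so that $g\ell^A\ge r^3$. We claim that
\begin{equation}\label{exc}
q_s(x,y)\le t^{-3}p_s(x,y).
\end{equation}
By Lemma~\ref{basic}(b) and \eqref{core},
\[
p_s(x,y)\ge\exp\{-s(a-3g)-Cr^2\}.
\]
If $s\le\ell^A$, a Gaussian bound gives $q_s\le C\exp(-c\ell^A)$, and \eqref{exc} follows because $a\to0$.

If $\ell^A<s\le L^3$, the excursions that leave $\Omega'$ contribute at most $\exp(-cL^5)$. The others contribute at most $t^Ce^{-s(a-2g)}$, by \eqref{semi} and \eqref{norms}. Since $gs\ge r^3$, \eqref{exc} follows again.

If $s>L^3$, then $q_s\le t^Ce^{-s(\mu^*+g')}$ by \eqref{norms}. Lemma~\ref{basic}(b) for the cube $C_{z^*}$ gives
\[
p_s(x,y)\ge\exp\{-s(\mu^*+CM^{-\sigma})-CL^2\}.
\]
As $g'\ge c\delta t^{-2\e}$ is much larger than $M^{-\sigma}$ and $1/L$, the claim is proved.

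The same three estimates show that the long excursions from $x\in K^+$ with a free endpoint and real duration $s$ have weight at most $t^{-3}v(s;x)$. For $s<1$ we use here that $v(s;x)\ge v(1;x)$.

By the Markov property, the paths with a long excursion on a given time interval have weight at most $t^{-3}v(t;x_0)$. There are $O(t^2)$ intervals. This proves (i).

\emph{Step 5: the laws.} By \eqref{logv},
\[
\min\Psi_{1-\delta}\le-\log v(t;x_0)\le\min\Psi_{1+\delta}
\]
on the event used above. Letting $t\to\infty$ and then $\delta\downarrow0$ in \eqref{void}, we get $\P(-\log v(t;x_0)>s(k))\to e^{-k}$ for every $k>0$. By monotonicity, this gives the first assertion of (iii).

The image of $L^{-d}dx\,\P(\lambda(C_0)\in dE)$ under $(x,E)\mapsto m_t(tE+\beta(x))$ is the Lebesgue measure on $(0,\infty)$. In particular $\int f_t=1$.

Fix $k>0$ and let $\chi(y)=(e^{-y}-e^{-k})_+$. By independence and \eqref{count}, uniformly in $z$,
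\[
\P(z\text{ is the only minimizer of }\Psi_1)\ge(1-o(1))\,\E[\chi(m_t(\Psi_1(z)))].
\]
For $x\in C_z$, \eqref{couple} and \eqref{lip} show that the last expectation differs from $\E[\chi(m_t(t\lambda(C_z)+\beta(x)))]$ by at most
\[
o(1)\,\P(\Psi_1(z)\le s(k+1))+o((L/t)^d).
\]
Both expectations vanish for $|z|>t$, so these errors sum to $o(1)$. Moreover, $z_t$ is the only minimizer of $\Psi_1$ with probability tending to one.

Thus, up to errors with sum $o(1)$, $\P(z_t=z)$ is bounded below by the integral over $C_z$ of a function which lies between $0$ and $f_t$ and has total mass $\int_0^\infty\chi=1-(k+1)e^{-k}$. Letting $k\to\infty$ proves the second assertion of (iii). \qed

\section{Scaling limits for long tailed potentials}
In this section the assumptions of Theorem~\ref{limit} are in force. We show that the lower tail of a local eigenvalue is locally exponential, and insert this into Theorem~\ref{main}(iii).

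\subsection{The optimal configuration}
The following variational problem is the one found in \cite{FU10}. Let
\[
\psi(q)=\min_\zeta\{u_0(q+\zeta)+|\zeta|^\theta\},\qquad p=\frac{d+\theta}{\alpha+\theta}.
\]
Then $\psi$ is bounded, $\psi\le u_0$, and $\int\psi=c_*$. The minimizers $\zeta$ are bounded, and $|q+\zeta|$ is bounded below at them. Hence $\psi$ is Lipschitz.

Where $\psi$ is differentiable, every minimizer satisfies $\nabla\psi(q)=\nabla u_0(q+\zeta)$, and $\nabla u_0$ is injective. So for almost every $q$ the minimizer $\zeta(q)$ is unique, and $\zeta(\cdot)$ is continuous at such $q$. It is nonzero for small $|q|$ and tends to zero at infinity. Rescaling $\zeta$ gives the first order condition
\begin{equation}\label{first}
\theta|\zeta(q)|^\theta=-\zeta(q)\cdot\nabla u_0(q+\zeta(q)).
\end{equation}

Replacing $u_0$ by $su_0$ multiplies $c_*$ by $s^p$. Therefore
\[
s\int u_0(q+\zeta(q))\,dq+\int|\zeta(q)|^\theta dq\ge c_*s^p,
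\]
with equality at $s=1$. Comparing derivatives there, we obtain
\begin{equation}\label{split}
\int u_0(q+\zeta(q))\,dq=pc_*,\qquad\int|\zeta(q)|^\theta dq=(1-p)c_* .
\end{equation}

\subsection{The lower tail of a local eigenvalue}
For small $E>0$, define $\rho$, $T$ and $I$ by
\[
E=pc_*\rho^{d-\alpha},\qquad T=\rho^{\alpha+\theta},\qquad I=(1-p)c_*\rho^{d+\theta}.
\]
Write $F_N(E)=\P(\lambda(\Lambda_N)\le E)$. The first assertion below is a finite volume form of the Lifshitz tail in \cite{FU10}. The second is the one we need.

\begin{prop}\label{tail}
Let $E\downarrow0$, $N/\rho\to\infty$ and $\log N=O(\log\rho)$. Then $\log F_N(E)\sim-I$, and for each $y\in\R$,
\[
F_N(E+y/T)/F_N(E)\longrightarrow e^y .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the lower bound.} Fix a large $k$. Require $|\xi_q-\rho\zeta(q/\rho)|\le1$ for $|q|\le k\rho$, and $|\xi_q|\le|q|/2$ for the other $q$. By \eqref{split}, this has probability at least $e^{-(1+o(1))I}$. It also forces $V\le(1+\eta_k+o(1))E$ on $\Lambda_{\rho/k}$, where $\eta_k\to0$ as $k\to\infty$.

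The kinetic energy $Ck^2\rho^{-2}$ is $o(E)$, because $\alpha<d+2$. Applying this at a slightly smaller energy and letting $k\to\infty$, we get $F_N(E)\ge e^{-(1+o(1))I}$.

\emph{Step 2: the typical configuration.} Choose $c_1>0$ and a smooth $\chi\ge0$ with compact support in $(c_1,\infty)$ such that
\[
J:=\theta\int|\zeta(q)|^\theta\chi(|\zeta(q)|)\,dq>0 .
\]
Let $\mathcal Q=\Z^d\cap\Lambda_{N+4\rho\log\rho}$. For lattice points $x\in\Lambda_{N+2}$, put
\[
S_1(x)=\sum_{|q-x|\le\rho\log\rho}|\xi_q|^\theta,\qquad
S_2(x)=\sum_{q\in\mathcal Q,\,|q-x|>\rho\log\rho}|\xi_q|^\theta1_{\{|\xi_q|\ge c_1\rho\}}.
\]
For each $\eta\in(0,1)$, independence gives $\E[e^{(1-\eta)(S_1+S_2)}]=e^{o(I)}$. Thus, for each fixed $s>0$,
\begin{equation}\label{cost}
\P\big(\max_x(S_1+S_2)(x)\ge sI\big)\le e^{-sI+o(I)}.
\end{equation}

Call $x\in\Z^d$ a \emph{well} if it is a nearest lattice point to some $x'\in\Lambda_N$ with $V(x')\le(1+1/\log\rho)E$. A well exists whenever $\lambda(\Lambda_N)\le E$. With $\psi_*=1+\sup\psi$, define the defect
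\[
\mathfrak d(q,\zeta)=\min\{u_0(q+\zeta),\psi_*\}+|\zeta|^\theta-\psi(q)\ge0 .
\]
It vanishes only at the minimizers. Since $u$ is positive and asymptotic to $u_0$, uniformly in $X$ we have
\[
\rho^\alpha u(x'-X)\ge(1-o(1))\min\{u_0((X-x)/\rho),\psi_*\}.
\]
We sum this over the traps and use $TE+I=c_*\rho^{d+\theta}$. At every well $x$, this gives
\begin{equation}\label{defect}
\rho^{-d}\!\!\sum_{|q-x|\le\rho\log\rho}\!\!\mathfrak d\Big(\frac{q-x}\rho,\frac{\xi_q}\rho\Big)+\frac{S_2(x)}{\rho^{d+\theta}}
\le\frac{S_1(x)+S_2(x)-I}{\rho^{d+\theta}}+o(1).
\end{equation}

The left side is nonnegative, so \eqref{cost} gives $F_N(E)\le e^{-(1-o(1))I}$. This proves the first assertion.

By \eqref{cost} and Step 1, there is an event $\mathcal A\subset\{\lambda(\Lambda_N)\le E\}$ with $\P(\mathcal A)\sim F_N(E)$ on which $\max(S_1+S_2)\le(1+o(1))I$. On $\mathcal A$ the left side of \eqref{defect} tends to zero uniformly. This has two consequences, uniformly over $\mathcal A$ and over the wells $x$.
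\begin{enumerate}
\item[(W1)] The function $q\mapsto\xi_{x+\lfloor\rho q\rfloor}/\rho$ converges to $\zeta(q)$ in measure on bounded sets.
\item[(W2)] If $k$ is so large that $\psi(q)<c_1^\theta/2$ for $|q|\ge k$, then only $o(\rho^d)$ sites $q\in\mathcal Q$ have both $|q-x|\ge k\rho$ and $|\xi_q|\ge c_1\rho$.
\end{enumerate}

All wells lie within distance $o(\rho)$ of each other. Otherwise, along a subsequence, the difference of two wells divided by $\rho$ would converge to a nonzero vector or to infinity. In the first case, (W1) would make $\zeta(\cdot)$ periodic, which is impossible. In the second case, (W1) at one well would contradict (W2) at the other, because $J>0$.

\emph{Step 3: the ground state.} On $\mathcal A$, fix a well $x$, and let $\phi$ be the normalized ground state in $\Lambda_N$, with eigenvalue $\lambda\le E$. By Step 2, $V\ge(1+1/\log\rho)E$ in $\Lambda_N$ outside a ball of radius $o(\rho)$ around $x$. For a Lipschitz function $\varphi$ vanishing on this ball,
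\[
\frac E{\log\rho}\int\varphi^2\phi^2\le\form(\varphi\phi)-\lambda\|\varphi\phi\|_2^2=\frac12\int|\nabla\varphi|^2\phi^2 .
\]
So the mass of $\phi^2$ outside a concentric ball is at least halved whenever the radius grows by $(E/\log\rho)^{-1/2}\le\rho^{1-c}$. Consequently, outside a ball of radius $o(\rho)$ around $x$, this mass is at most $\exp(-\rho^c)$.

Let $u_\phi$ be as in the proof of Lemma~\ref{move}. It follows that, uniformly for $|X-x|/\rho$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{field}
u_\phi(X)\sim u_0(X-x),\qquad\nabla u_\phi(X)=\nabla u_0(X-x)+o(\rho^{-\alpha-1}).
\end{equation}

Call $q\in\mathcal Q$ \emph{active} if $|\xi_q|/\rho$ lies in the support of $\chi$. There are $O(\rho^d)$ active sites on $\mathcal A$. We may assume that all of them satisfy
\begin{equation}\label{away}
|X_q-x|>c_1\rho/4 .
\end{equation}
Indeed, if \eqref{away} fails, then $|q-x|\ge3c_1\rho/4$. Replacing $\xi_q$ by any vector of norm at most one then lowers $u_\phi(X_q)$, and so preserves $\lambda(\Lambda_N)\le E$. The event that all such replacements give $\lambda(\Lambda_N)\le E$ is independent of $\xi_q$ and has probability at most $CF_N(E)$. Hence the part of $\mathcal A$ that we discard has probability at most
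\[
C|\mathcal Q|\,\P(|\xi_0|\ge c_1\rho)F_N(E)=o(F_N(E)).
\]

\emph{Step 4: stretching the displacements.} Put $\eta=-y/(J\rho^{d+\theta})$. To each $\xi_q$, $q\in\mathcal Q$, apply the diffeomorphism
\[
\xi_q\longmapsto\xi_q\big(1+\eta\chi(|\xi_q|/\rho)\big).
\]
Only active traps move, and the map does not depend on the position of the well. On $\mathcal A$, by \eqref{field}, \eqref{away}, (W1), (W2) and \eqref{first}, the energy $\form(\phi)$ changes by
\begin{align*}
&\eta\sum_{q\text{ active}}\chi(|\xi_q|/\rho)\,\xi_q\cdot\nabla u_0(X_q-x)+o(|\eta|\rho^{d-\alpha})\\
&\qquad=-\eta\rho^{d-\alpha}(J+o(1))=\frac{y+o(1)}T .
\end{align*}
The logarithm of the probability density, including the Jacobian, changes by
\[
-\eta\theta\sum_{q\text{ active}}|\xi_q|^\theta\chi(|\xi_q|/\rho)+O(|\eta|\rho^d+\eta^2\rho^{d+\theta})=y+o(1).
\]
Changing variables, we obtain
\[
F_N(E+(y+o(1))/T)\ge(e^y-o(1))F_N(E).
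\]
By monotonicity, $\liminf F_N(E+y/T)/F_N(E)\ge e^y$ for every real $y$. Applying this at the energy $E+y/T$, with $-y$ in place of $y$, gives the opposite bound.
\end{proof}

\subsection{Proof of Theorem \ref{limit}}
Consider the energies $E$ with $d\ell/2\le I\le2d\ell$. For these, $\rho$ and $T$ are of the order of powers of $\ell$. Let $N=\ell^C$, with $C$ so large that $N'=\sqrt N$ satisfies $N'\ge2b+\rho$ and $(N')^{-\sigma}=o(1/T)$. We claim that, uniformly in this range,
\begin{equation}\label{boxes}
L^{-d}F_L(E)\sim N^{-d}F_N(E).
\end{equation}

For the upper bound, use \eqref{IMS} at scale $N'$. The cubes of side $N'$ that meet $\Lambda_L$ are each contained in one of $(1+o(1))(L/N)^d$ lattice translates of $\Lambda_N$. Thus
\[
F_L(E)\le(1+o(1))(L/N)^dF_N(E+o(1/T)).
\]

For the lower bound, place $(1-o(1))(L/N)^d$ lattice translates of $\Lambda_N$ in $\Lambda_L$, with disjoint $N'$-neighborhoods in the sup-distance. Truncate their potentials to these neighborhoods, as in Lemma~\ref{low}. The eigenvalues become independent, and on $\good$ they change by $o(1/T)$. Since $L^dF_N(E)\to0$, we get
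\[
F_L(E+o(1/T))+\P(\good^c)\ge(1-o(1))(L/N)^dF_N(E).
\]
Proposition~\ref{tail} removes the energy shifts and shows that $\P(\good^c)$ is negligible. This proves \eqref{boxes}.

Define $a_t=\inf\{E:N^{-d}F_N(E)\ge R_t^{-d}\}$. At $E=a_t$ we have $I\sim d\ell$, and hence $T\sim t/R_t$. By Proposition~\ref{tail} and \eqref{boxes},
\[
G_t(y):=R_t^dL^{-d}F_L(a_t+yR_t/t)\longrightarrow e^y .
\]
Since $T$ increases as $E$ decreases, iterating Proposition~\ref{tail} gives $G_t(y)\le Ce^{y/2}$ for $y\le0$, as long as the energy has $I\le2d\ell$. Beyond that point $G_t\le t^{-d+o(1)}$, and $G_t$ vanishes for $y<-\ell^C$. Dominated convergence now gives
\[
m_t(ta_t+R_ty)=d\,|\ball|\int_{-\infty}^y(y-y')^{d-1}G_t(y')\,dy'\longrightarrow d!\,|\ball|\,e^y .
\]
Together with Theorem~\ref{main}(iii), this proves the limit law for the total mass.

Finally, the measures $dG_t$ converge vaguely to $e^ydy$. Therefore
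\[
\liminf_{t\to\infty}R_t^df_t(R_tx)\ge\int_\R\exp\big\{-d!\,|\ball|\,e^{y+\beta(x)}\big\}e^ydy=\frac{e^{-\beta(x)}}{d!\,|\ball|}.
\]
The right side and the functions $R_t^df_t(R_t\,\cdot)$ are probability densities, so the latter converge to the former in $L^1$. Since $L=o(R_t)$, Theorem~\ref{main}(iii) gives the limit law of $Z_t/R_t$. \qed

\end{document}
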